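\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theo}{Theorem}
\newtheorem*{coro}{Corollary}
\newtheorem*{prop}{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\step}[1]{\bigskip\noindent{\bf Step #1.}\par\medskip}
\newcommand{\ba}{\mathbf a}\newcommand{\bh}{\mathbf h}\newcommand{\bu}{\mathbf u}

\title{On the ergodicity of the compressed Toda chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the open Toda chain in the thermodynamic limit, in the case when the external force compresses it. We prove that the semi-infinite chain is ergodic, and weakly mixing, with respect to the Gibbs measure, for every temperature and every strength of the force. For the finite chain it follows that time averages near an end converge to Gibbs averages, however the number of particles and the averaging time tend to infinity. The proof is a scattering argument for one very fast soliton.
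\end{abstract}

Toda's chain \cite{To}, with $N$ particles and a constant force on each end, has the Hamiltonian
\[
H_c=H_0+c(q_1-q_N),\qquad H_0=\frac12\sum_{n=1}^Np_n^2+\sum_{n=1}^{N-1}e^{q_n-q_{n+1}} .
\]
For $c=0$ it has Flaschka's Lax pair \cite{Fl}, and Moser \cite{Mo} solved it and computed its scattering. Deift, Li, Spohn, Tomei and Trogdon \cite{DLSTT} proved that it is still integrable for $c>0$. They used Moser's remark that an asymptotically free system inherits the integrals of the free one.

Their motivation came from statistical mechanics, where the main case is $c<0$: only then can $e^{-\beta H_c}$ be normalized modulo translations. That case was left open. The computations in \cite{DLSTT} show an almost periodic motion which eventually breaks down, and Patra and Flach \cite{PF} have since found a positive Lyapunov exponent numerically. So one does not expect a solution formula. What statistical mechanics needs to know is whether, for large $N$, time averages agree with Gibbs averages.

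Put $P=-c>0$, $r_n=q_{n+1}-q_n$ and $b_n=e^{-r_n/2}$. The equations of motion are
\begin{equation}\label{eq}
\dot q_n=p_n,\qquad \dot p_n=b_{n-1}^2-b_n^2,
\end{equation}
with $b_0^2=b_N^2=P$. Under the Gibbs measure all the $p_n$ and $r_n$ are independent, $\sqrt\beta\,p_n$ is standard Gaussian, and $\beta b_n^2$ has the Gamma distribution of shape $\beta P$. Letting $N\to\infty$, we obtain the semi-infinite chain: equations \eqref{eq} for all $n\ge1$, with $b_0^2=P$. Its flow $U_t$ preserves the infinite product measure $\mu$ (see Step 1). A function is \emph{local} if it depends on finitely many $p_n,r_n$.

\begin{theo}
For all $P>0$ and $\beta>0$, the flow $U_t$ is ergodic and weakly mixing with respect to $\mu$. That is, if $F$ is measurable, $\alpha\in\mathbb R$, and $F\circ U_t=e^{i\alpha t}F$ almost everywhere for each $t$, then $F$ is almost everywhere constant.
\end{theo}

\begin{coro}
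Let $c<0$, let $U_t^N$ be the flow of $H_c$, and let $g\in L^2(\mu)$ be local. Then
\[
\frac1T\int_0^Tg\circ U_t^N\,dt\longrightarrow\int g\,d\mu\quad\text{in }L^2(\mu)
\]
as $N\to\infty$ and $T\to\infty$, with no relation imposed between $N$ and $T$.
\end{coro}

In particular one may let $T\to\infty$ first. Whatever integrals the finite chain has, they become independent of the state near its end.

Ergodic theorems for infinite Hamiltonian systems are scarce. They are known for the ideal gas \cite{VS}, hard rods \cite{AGL} and harmonic crystals \cite{LL}, and for a finite system coupled to a linear field \cite{JP}. Closest to ours is the theorem of Boldrighini, Pellegrinotti, Presutti, Sinai and Soloveichik \cite{BPPSS}, on a heavy particle pushed by a constant force against a semi-infinite ideal gas. In all these models the infinite part of the system is linear or reduces to free motion. For the unforced Toda lattice, Aggarwal and Nicoletti have recently obtained the equilibrium fluctuations and the hydrodynamic limit \cite{AN1,AN2}, relying on its exact solvability. We know of no earlier ergodic theorem for a chain that is anharmonic throughout and cannot be solved. We do not prove strong mixing, and we make no claim about ergodicity for fixed $N$.

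The idea of the proof is as follows. A soliton of large speed $v$ that reaches the end throws the first particle out. This particle absorbs the force for a time close to $2v/P$, during which the others move as an unforced Toda chain. It then falls back, and the soliton leaves. Long before and long after this flight the soliton is far from the end, where an invariant function cannot see it. By varying the length of the flight, we find that an invariant function is also invariant under the unforced flow. The two flows have no common invariants. This is a version of Hopf's argument, with Moser's wave operator used for the soliton alone.

The difficulty is that the tail of the soliton acts on the end at all times, and the forced flow may amplify its effect exponentially. The tail decays like $e^{-v|t|}$. In equilibrium one waits a time of about $e^{v^2/2}$ for such a soliton, so we must follow it for that long. Over such times we show that the rate of amplification is at most $0.9v$.

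In Step 1 we construct the flow and a finite model for it. In Step 2 we add a soliton to a solution, exactly. In Step 3 we define a random flight and state the main estimate, which is proved in Steps 4 and 5. In Step 6 we show that a flight at a random time is not a rare event. Step 7 completes the proof.

\step1

Multiplying $p_n$ and $b_n$ by $\sqrt\beta$ and rescaling time, we may take $\beta=1$. We need two elementary estimates.

Consider a stationary solution in which, at each time, the $p_n$ are standard Gaussians and the $b_n^2$ are Gamma variables of shape at most $P$, all independent. Apply $\sup h\le h(0)+\int_0^1|\dot h|$ to $h=\exp(0.999(b_n^2+p_n^2/2))$. This gives
\begin{equation}\label{tail}
\operatorname{Prob}\Big(\sup_{0\le t\le1}(b_n^2+p_n^2/2)>x\Big)\le Ce^{-0.999x}.
\end{equation}
Next, suppose that two solutions have the same initial $q_n,p_n$ for $n\le L$, and that both satisfy $b_n\le K$ for $0\le n\le L$ and $|t|\le T$. Then $|\ddot q_n-\ddot q_n'|$ is at most $2K^2$ for $n\le L$, and at most $4K^2\max_{m\le n+1}|q_m-q_m'|$ for $n<L$. By induction,
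\begin{equation}\label{cone}
|q_n-q_n'|\le\frac{(2KT)^{2k}}{(2k)!},\qquad k=L+1-n,
\end{equation}
and a similar bound for the momenta follows.

By \eqref{tail}, \eqref{cone} and the Borel--Cantelli lemma, $U_t^N$ converges coordinatewise and locally uniformly in $t$, $\mu$-almost surely. The limit $U_t$ preserves $\mu$ and satisfies $b_n^2\le C\log(n+2)$ on bounded time intervals. By \eqref{cone} it is the only such solution, so it is a flow. This is the construction of \cite{LLL}.

It is convenient to work with finite chains whose right end is free. From now on a \emph{chain with force $f(t)$} is a solution of \eqref{eq} with finitely many particles, with $b_0^2=f(t)$, and with no force beyond the last particle. We write $U_t$ for its flow when $f=P$, and $V_t$ when $f=0$. States are taken modulo translations, and \emph{volume} means $dp\,dr$. For $N$ particles let $\mu_N$ be the probability measure with density
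\[
G_N=Z_N^{-1}e^{-H_0-P\ell},\qquad \ell=\bar q-q_1=\sum_n(1-n/N)\,r_n,
\]
where a bar denotes the mean over the particles. Under $\mu_N$, $b_n^2$ has shape $P(1-n/N)$. This is the matrix model of Dumitriu and Edelman \cite{DE}, which Spohn \cite{Sp} brought into the study of the Toda chain. The flow of $H_0+P\ell$ is $U_t$ followed by subtracting $Pt/N$ from every momentum. So $\mu_N$ is stationary up to this shift, and
\begin{equation}\label{RN}
\frac{G_N(U_t\omega)}{G_N(\omega)}=e^{-Pt\bar p-P^2t^2/2N},\qquad
\frac{G_N(V_t\omega)}{G_N(\omega)}=e^{P(q_1(V_t\omega)-q_1(\omega))-Pt\bar p}.
\end{equation}

Our large parameter is $v$, and we set
\[
D=e^{0.51v^2},\qquad N=\lceil e^{1.1v^2}\rceil,\qquad M=N-1 .
\]
Since $D\ll\sqrt N$, the first ratio in \eqref{RN} tends to $1$ in probability for $|t|=O(D)$. On the first $L=\lceil v^2D\rceil$ sites, the relative entropy of $\mu_N$ with respect to $\mu$ is $O(L^3/N^2)=o(1)$. We can therefore couple the two measures and apply \eqref{tail} and \eqref{cone} with $K=2v$. For a bounded, uniformly continuous local function $g$ we obtain
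\begin{equation}\label{transfer}
\int|g\circ U_t-e^{i\alpha t}g|\,d\mu_N=\int|g\circ U_t-e^{i\alpha t}g|\,d\mu+o(1),
\end{equation}
uniformly for $|t|\le3D$. The same holds for $\mu_M$.

\step2

For a finite state $\omega$, let $J=J_\omega$ be the Jacobi matrix with diagonal entries $p_n$ and off-diagonal entries $b_n$. Let $\nu_\omega=\sum\gamma_k\delta_{x_k}$ be $e^{-q_1}$ times its spectral measure at the first basis vector. We use the following standard facts \cite{Mo,DLSTT}. The map $\omega\mapsto\nu_\omega$ is a bijection onto the positive measures with the right number of atoms, and $dq\,dp=\prod dx_k\,d\log\gamma_k$. The flow $V_t$ multiplies $\nu_\omega$ by $e^{-tx}$. We have $H_0=\frac12\sum x_k^2$, and $e^{-(q_1+\dots+q_n)}$ is the $n\times n$ Hankel determinant $\Delta_n(\nu_\omega)$ of the moments. In particular
\[
Q_\omega(t):=q_1(V_t\omega)=q_1-\log(e^{-tJ})_{11}=-\log\int e^{-tx}d\nu_\omega
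\]
is concave in $t$.

We need two facts about the dependence of $Q_\omega$ on $\omega$. First, if $\|J_\omega\|=O(v)$ and all the $q_n,p_n$ of $\omega$ and $\omega'$ differ by at most $\delta\le1$, then
\begin{equation}\label{lip}
|Q_\omega(t)-Q_{\omega'}(t)|\le C\delta(1+v|t|).
\end{equation}
Indeed, $(e^{-tJ})_{11}$ does not change if the off-diagonal entries of $-tJ$ are replaced by their absolute values, and it is then increasing in every entry. Hence $(e^{-tJ'})_{11}\le e^{C\delta v|t|}(e^{-e^\delta tJ})_{11}\le e^{C'\delta v|t|}(e^{-tJ})_{11}$, and the same holds with $J$ and $J'$ exchanged.

Second, let $Z(t)$ be a chain with force $f(t)$, and put $Q_t(\sigma)=q_1(V_{\sigma-t}Z(t))$. Differentiating $(e^{-(\sigma-t)J})_{11}$ with respect to $p_1$ by Duhamel's formula gives
\begin{equation}\label{kick}
\partial_tQ_t(\sigma)=f(t)\int_t^\sigma e^{Q_t(t)+Q_t(\sigma)-Q_t(x)-Q_t(t+\sigma-x)}\,dx .
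\end{equation}
By concavity the integrand is at most $1$.

Now let $\omega$ have $M$ particles, let $\lambda\notin\operatorname{spec}J_\omega$ and let $w>0$. Define $\iota(\omega,\lambda,w)$ to be the state of $N$ particles with measure $\nu_\omega+we^{-q_1}\delta_\lambda$. We regard it as $\omega$ with a soliton of velocity $\lambda$ added, far from the left end if $w$ is small. The map $\iota$ is $N$-to-one, and it locally carries $d\omega\,d\lambda\,d\log w$ to volume. It changes $H_0$, $q_1$ and $\sum q_n$ by the respective amounts
\begin{equation}\label{ins}
\tfrac12\lambda^2,\qquad-\log(1+w),\qquad q_1-\log w-2\log|\det(\lambda-J_\omega)| .
\end{equation}

The time-dependent form of this operation is the double commutation method \cite{De,GT}. Let $Z(t)$ be a chain of $M$ particles with force $f(t)$, fix $\lambda$, and let
\begin{equation}\label{zs}
\dot\psi_1=\tfrac12(p_1-\lambda)\psi_1+\phi,\qquad
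\dot\phi=-\tfrac12(p_1-\lambda)\phi-f\psi_1,\qquad\dot\Theta_0=-\phi\psi_1 ,
\end{equation}
with $\Theta_0>0$. Define recursively
\[
\phi_0=\phi,\quad\zeta_n=(\lambda-p_n)\psi_n-\phi_{n-1},\quad\psi_{n+1}=\zeta_n/b_n,\quad\phi_n=b_n\psi_n,
\]
stopping at $\zeta_M$, and put $\Theta_n=\Theta_0+\psi_1^2+\dots+\psi_n^2$. Induction on $n$ gives
\[
\dot\psi_n=\tfrac12(\lambda-p_n)\psi_n-\zeta_n,\quad
\dot\zeta_n=\tfrac12(p_n-\lambda)\zeta_n+b_n^2\psi_n,\quad\dot\Theta_n=-\psi_n\zeta_n
\]
for $1\le n\le M$, where $b_M=0$. Assume that $\zeta_M\neq0$, and set
\begin{equation}\label{dress}
\tilde q_n=q_n-\log\frac{\Theta_n}{\Theta_{n-1}}\quad(n\le M),\qquad
\tilde q_N=q_M-\log\frac{\zeta_M^2}{\Theta_M}.
\end{equation}
Then $b_n^2+(\log\Theta_n)''=e^{\tilde q_n-\tilde q_{n+1}}$ for $1\le n\le M$, while
\[
f+(\log\Theta_0)''=(f-\phi^2/\Theta_0)(1+w),\qquad w:=\psi_1^2/\Theta_0 .
\]
It follows that \eqref{dress} is a chain $\tilde X(t)$ of $N$ particles, and that its force is exactly $P$ if we choose
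\begin{equation}\label{force}
f=\frac P{1+w}+\frac{\phi^2}{\Theta_0}.
\end{equation}

If $\phi=0$, the $\psi_n/\psi_1$ are the orthonormal polynomials of $J_Z$ evaluated at $\lambda$. Adding the atom then multiplies $\Delta_n$ by $\Theta_n/\Theta_0$ for $n\le M$, and one finds that $\tilde X=\iota(Z,\lambda,w)$. (The momenta follow from the positions by differentiating along $V_t$.) More generally, if $\psi_1\ne0$, put $\rho=\phi/\psi_1$ and let $Z'$ be $Z$ with $p_1$ replaced by $p_1+\rho$. The recursion for $Z'$ with $\phi=0$ gives the same $\psi_n$, so
\begin{equation}\label{same}
\tilde X=\iota(Z',\lambda,w),\ \text{ except that its first momentum is less by }\rho(1+w).
\end{equation}

\step3

Fix a smooth, compactly supported function $\varphi\ge0$ of the first few coordinates, with $\int\varphi\,d\mu=1$. Fix continuous probability densities $\chi_\pm$ supported in $[-1,1]$. Constants may depend on these and on $P$. ``With high probability'' means with probability tending to $1$ as $v\to\infty$, and all estimates below are understood in this sense.

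Choose a state $\omega$ of $M$ particles with law proportional to $\varphi\mu_M$. Normalize $q_1(\omega)=0$ and write $Q=Q_\omega$. We claim that
\begin{equation}\label{Q}
|\dot Q(t)|\le(\log\log v)\sqrt{\log(2+|t|)}\quad\text{for all }t,\qquad
\dot Q(v/P)\le-\tfrac13\sqrt{\log v}.
\end{equation}
The leading $k\times k$ block of $J$ has norm at most $K\sqrt{\log(k+2)}$ for all $k$, with a tight random constant $K$. Summing the Taylor series of $(e^{-tJ})_{11}$ gives $-Q(t)\le C_K(1+|t|)\sqrt{\log(2+|t|)}$, and the first bound follows by concavity.

For the second, some $k\le\sqrt v$ has $p_k\le-\frac12\sqrt{\log v}$. By the positivity used in \eqref{lip},
\[
|(e^{-J})_{1k}|\ge e^{-\max_{n\le k}|p_n|}\,\frac{b_1\cdots b_{k-1}}{(k-1)!}\ge e^{-v^{2/3}},\qquad
(e^{-tJ})_{11}\ge(e^{-J})_{1k}^2\,e^{-(t-2)p_k}.
\]
Take $t=v/P$ and use $\dot Q(t)\le Q(t)/t$.

Let $\tau(\omega)$ be the positive root of $Q(t)=-vt+Pt^2/2$. Given $\omega$, choose $s_-$ and $s_+$ independently, with densities $\chi_-(s)$ and $\chi_+(s-\tau(\omega))$. Let $y(t)$ be the parabola with $\ddot y=P$ and $y(s_\pm)=Q(s_\pm)$, and put
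\[
\lambda_\pm=\dot y(s_\pm)=\frac{Q(s_+)-Q(s_-)}{s_+-s_-}\pm\frac P2(s_+-s_-).
\]
By \eqref{Q},
\[
s_+=\frac{2v}P+O(\log v),\quad\lambda_-=-v+O(1),\quad\lambda_+=v+O(\log v),\quad
\frac{\partial\lambda_\pm}{\partial s_\mp}=-\frac P2+o(1).
\]

Put $t_0=v/P$. Let $X(t)$ be the chain of $N$ particles with force $P$ which, at time $t_0$, has its first particle at $(y(t_0),\dot y(t_0))$ and the others in the state $V_{t_0}\omega$. This is our random flight. The Jacobian of $(s_-,s_+)\mapsto(y(t_0),\dot y(t_0))$ has modulus
\[
\frac{|\dot Q(s_-)-\lambda_-|\,|\dot Q(s_+)-\lambda_+|}{s_+-s_-}=(1+o(1))\frac{Pv}2 .
\]
So $X(t_0)$ has density $(1+o(1))R$ with respect to volume, where
\begin{equation}\label{R}
R=R(\omega,s_-,s_+)=\frac2{Pv}\,\chi_-(s_-)\,\chi_+(s_+-\tau(\omega))\,\varphi(\omega)G_M(\omega).
\end{equation}
Finally, let
\[
Y_\pm(t)=U_{t-s_\pm}V_{s_\pm}\omega .
\]
These are forced chains without the soliton, after and before the flight.

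\begin{prop}
For $T\in[D,2D]$ there are random variables $w_\pm$, with $\log w_\pm=-(1+o(1))vT$, such that the laws of $X(\pm T)$ and of $\iota(Y_\pm(\pm T),\lambda_\pm,w_\pm)$ differ by $o(1)$ in total variation. The estimates are uniform in $T$.
\end{prop}

Time reversal, $(t,p,\lambda)\mapsto(-t,-p,-\lambda)$, exchanges the two signs. We write out the proof for the minus sign, with $s=s_-$, $\lambda=\lambda_-$ and $Y=Y_-$. We use only bounds that hold for both signs, such as $\lambda=-(1+o(1))v$, except at one point in Step 5, where we treat the two cases separately.

Cover $[-T,s+4]$ by consecutive unit intervals with endpoints $t^j=-T+j$, $j\ge0$. Call an interval \emph{rough} if, at some time in it, $Y$ has $|p_n|+b_n>v^{3/4}$ for some $n\le v^5$. Otherwise call it \emph{calm}. With high probability $Y$ has the following properties.
\begin{enumerate}
\item[(a)] $b_n^2+p_n^2/2\le1.615v^2$ for all $n$, on all the intervals.
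\item[(b)] For every $j$, at most $j/v^4$ of the last $j$ intervals are rough.
\item[(c)] $\operatorname{dist}(\lambda,\operatorname{spec}J)\ge N^{-2}$ at all the times $t^j$.
\item[(d)] At time $-T$, $\operatorname{tr}J^4\le vN$, and $b_n\ge e^{-v^2}$ for $n\le v$.
\end{enumerate}
To see this, first give $(Y(s),s,\lambda)$ the measure $\mu_M\otimes ds\otimes d\lambda$ on $|s|,|\lambda|\le Cv$. Each property then fails on a set of measure $O(e^{-v^{1.4}})$. For (a) use \eqref{tail} and $ND\approx e^{1.61v^2}$. For (b) use \eqref{tail} and the maximal ergodic inequality. For (c) note that the excluded values of $\lambda$ have measure $O(D/N)$. For (d) use Chebyshev's inequality and the Gamma distribution. Now by \eqref{RN} and \eqref{Q}, the actual law of $(Y(s),s,\lambda)$ has density at most $e^{Cv\log v}$ with respect to this measure, apart from an event of probability $o(1)$. This proves the claim.

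By (d), at most $16N/v^3$ eigenvalues exceed $v/2$ in modulus at time $-T$. With (a) and (c) this gives
\begin{equation}\label{det}
\log|\det(\lambda-J_{Y(-T)})|=N(\log v+o(1)).
\end{equation}

\step4

We follow the soliton from time $-T$ until it reaches the end at time $s$. Along $Y$, in the variables $(\psi_1,\phi/\sqrt P)$, the first two equations of \eqref{zs} read
\begin{equation}\label{lin}
\dot\ba=\begin{pmatrix}k&\sqrt P\\-\sqrt P&-k\end{pmatrix}\ba,\qquad 2k=p_1-\lambda .
\end{equation}
On calm intervals $2k=(1+o(1))v$, and $|2k|\le3v$ always. Moreover
\[
\frac d{dt}\log|\ba|^2=2k\,\frac{a_1^2-a_2^2}{|\ba|^2}.
\]
By (b), the propagator of \eqref{lin} from $t'$ to $t$ therefore has norm at most $e^{0.51v(s-t')}$ for $t'\le t\le s$.

Let $\ba$ be the solution with $a_2(-T)=0$, $a_1(-T)>0$ and $|\ba(s)|=1$, and define $w_-=|\ba(-T)|^2$. We claim that
\begin{equation}\label{grow}
\begin{aligned}
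&\log|\ba(t)|^2=(1+o(1))v(t-s)&&\text{on }[-T,s],\\
&|a_2|\le v^{-1/2}|a_1|&&\text{on }[s-v^3,s].
\end{aligned}
\end{equation}

For any solution of \eqref{lin}, the ratio $x$ of the first component to the second satisfies $\dot x=2kx+\sqrt P(1+x^2)$. On calm intervals, $\dot x/x\ge v/2$ whenever $v^{-1/2}\le|x|\le v^{1/2}$. Thus we have:
\begin{itemize}
\item[$(*)$] If $|x|\le v^{1/2}$ at some time, then, going backwards through calm intervals, $|x|$ falls below $v^{-1/2}$ within a time $O(v^{-1}\log v)$ and stays there. The squared norm then grows backwards at the rate $(1+o(1))v$.
\end{itemize}

Let $\bh$ be the solution of \eqref{lin} for which $\zeta_M=0$, normalized by $|\bh(s)|=1$. The condition $\zeta_M=0$ is preserved in time, and it means that $h_1/h_2=\sqrt P\,m$, where $m=(\lambda-J)^{-1}_{11}$. By (c), $|m|\le N^2$ at the times $t^j$.

At the right endpoint of a calm interval we even have $|m|\le1$. Indeed, let $\mathcal G$ be the resolvent of the leading block of size $n=\lfloor v^5\rfloor$. Then
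\[
m=\mathcal G_{11}+b_n^2\,\mathcal G_{1n}^2\,(\lambda-J)^{-1}_{n+1,n+1},
\]
and the Neumann series gives $|\mathcal G_{11}|\le2/v$ and $|\mathcal G_{1n}|\le2^{-n}$. So $(*)$ applies to $\bh$ on every calm interval. By (b),
\[
\log|\bh(t)|^2=(1+o(1))v(s-t)+O(v),\qquad|h_2(t^j)|\ge e^{-Cv^2}|\bh(t^j)| .
\]

Rescale $\ba$ for the moment so that $\det(\ba,\bh)=1$. At the times $t^j$ write $\ba=\xi_j\bh+(1/h_2,0)$, so that $\xi_0=0$. Propagating over one interval gives
\[
|\xi_{j+1}-\xi_j|\le\frac{e^{Cv}}{|h_2(t^j)h_2(t^{j+1})|}.
\]
Summing gives an upper bound for $|\ba|$, and $|\ba||\bh|\ge1$ gives a lower bound. Together they yield
\[
\log|\ba(t)|^2=(1+o(1))v(t-s)+O(v^2).
\]
If the second assertion of \eqref{grow} failed at some time, then by $(*)$ and (b), $|\ba|$ would grow backwards from that time down to $s-v^4/2$. This contradicts the last formula. So the second assertion holds. It implies that $\frac d{dt}\log|\ba|^2=(1+o(1))v$ on $[s-v^3,s]$, and the first assertion follows.

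Now solve the coupled system \eqref{eq}, \eqref{zs}, \eqref{force} for $Z$ and $\bu=(\psi_1,\phi/\sqrt P)/\sqrt{\Theta_0}$, starting from $Z(-T)=Y(-T)$ and $\bu(-T)=\ba(-T)$. By Step 2,
\[
\tilde X(t)=U_{t+T}\,\iota(Y(-T),\lambda,w_-).
\]
Let $\delta$ be the vector of differences between the positions of $Z$ and $Y$, and put $E^2=|\dot\delta|^2+\Omega^2|\delta|^2$ with $\Omega=1.8v$. We claim that on $[-T,s]$
\begin{equation}\label{track}
E\le\frac Cv\,e^{0.99v(t-s)},\qquad|\bu-\ba|\le\frac Cv\,|\ba| .
\end{equation}

We may assume that $E\le1$ and $|\bu|\le2|\ba|$, since \eqref{track} improves on both. Then $\ddot\delta=-A\delta+(f-P)e_1$. Here $A$ is a discrete Laplacian whose weights lie between the values of $b_n^2$ for $Y$ and for $Z$. By (a) these weights are at most $1.62v^2$, so $0\le A\le6.48v^2=2\Omega^2$. Therefore
\[
E\dot E=\dot\delta\cdot(\Omega^2-A)\delta+(f-P)\dot\delta_1\le\tfrac12\Omega E^2+|f-P|E .
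\]
Since $\Omega/2=0.9v$ and $|f-P|\le P|\bu|^2\le Ce^{0.99v(t-s)}$, the first bound follows.

The vector $\bu$ solves \eqref{lin} with the matrix perturbed by $O(E+|\bu|^2)$. Duhamel's formula gives
\[
|\bu-\ba|(t)\le C\int_{-T}^te^{(0.99+0.495-0.51)v(t'-s)}\,dt',
\]
and with \eqref{grow} this proves the second bound.

We next show that the map
\[
(\omega,s_-,s_+)\longmapsto z=(Y(-T),\lambda,\log w_-)\longmapsto\iota(z)
\]
is one-to-one on the set where \eqref{Q} and (a)--(d) hold. The point $z$ determines $s$, which is the first time at which $|\ba|=1$. It then determines $\omega$ and $s_+$. It remains to see that $\iota(z)$ determines which of its eigenvalues is $\lambda$.

Consider the time $t=-v^2$. There $w=e^{-(1+o(1))v^3}$ and $|\rho|\le1$. Let $n=\lceil v^4\rceil$. Apart from a change of at most $2$ in its first entry, the leading $n\times n$ block of $J_{\tilde X}$ is, by \eqref{same}, the compression of multiplication by $x$ to the polynomials of degree less than $n$ in $L^2(\pi+w\delta_\lambda)$. Here we may take $\pi$ to be the spectral measure of the leading $n\times n$ block of $J_{Z'}$. By (b) it is supported in $[-v/10,v/10]$.

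Restricting to the polynomials that vanish at $\lambda$, we see that the block has at most one eigenvalue below $-v/2$. The polynomial $(x/\lambda)^{n-1}$, once normalized, is an approximate eigenvector for $\lambda$ with error $O(\sqrt w)$. So the lowest eigenvalue of the block equals $\lambda+o(N^{-2})$. By (c), this singles out $\lambda$ among the eigenvalues of $\iota(z)$.

To find the Jacobian of $(\omega,s_-,s_+)\mapsto z$, replace $s_+$ by $\lambda$, then $\omega$ by $Y(-T)$, and then $s$ by $\log w_-$. The three factors are $(1+o(1))P/2$, $1$, and $(1+o(1))v$, the last by \eqref{grow}. Since $\iota$ and $U_t$ preserve volume, we conclude that on the good set
\begin{equation}\label{dens}
z\text{ and }\tilde X(t_0)\text{ both have density }(1+o(1))R(\omega,s_-,s_+).
\end{equation}

\step5

We now follow the soliton out through the end. Put $\kappa=\rho w$. From \eqref{zs} and \eqref{force},
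\[
f=\frac P{1+w}+\rho\kappa,\qquad\dot\rho=(\lambda-p_1)\rho-f-\rho^2,
\]
\[
\dot\kappa=-\frac{Pw}{1+w}+\rho\kappa,\qquad\frac{\dot w}w=p_1-\lambda+2\rho+\kappa .
\]
At time $s$ we have $w=1+o(1)$ and $\rho,\kappa=O(v^{-1/2})$. As long as $|p_1|\le v^{4/5}$, these equations give, for $t\in[s,s+4]$,
\begin{equation}\label{ode}
\rho=O(v^{-1/2}),\quad\kappa=-P(t-s)+o(1),\quad\frac{\dot w}w=(1+o(1))v,\quad0\le f\le\frac Cw .
\end{equation}

Let $Q_t(\sigma)=q_1(V_{\sigma-t}Z(t))$ and $t_*=s-3v^{-1}\log v$. We claim that for $t\in[t_*,s+4]$
\begin{equation}\label{Qt}
Q_t(\sigma)-Q(\sigma)=\begin{cases}O(\log v)&\text{for }|\sigma|=O(v),\\ o(1)&\text{for }|\sigma|\le2.\end{cases}
\end{equation}
At time $t_*$, \eqref{track} and \eqref{lip} show that $Q_t$ differs by $o(1)$ from the corresponding function for $Y$. At time $s$ the latter equals $Q$. The impulse $\int f\,dt$ received by $Y$ on $[t_*,s]$ is $O(v^{-1}\log v)$, and so is the impulse received by $Z$ on $[t_*,s+4]$. Hence \eqref{kick} gives the first bound. By concavity it implies $p_1=\partial_\sigma Q_t(t)=O(\log v)$, which justifies \eqref{ode} on the whole interval.

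For the minus sign, the second bound also follows at once from \eqref{kick}, because $|\sigma-t|=O(1)$. For the plus sign, in the original direction of time, we have $t=s_++O(1)$, and we need to bound the integral in \eqref{kick} more carefully. Let $L=\log^2v$. By the first bound and \eqref{Q}, the exponent at $x=\sigma+L$ is at most
\[
L\big(\dot Q(v/P)-\dot Q(2L)\big)+O(\log v)\le-L .
\]
The exponent is convex in $x$ and symmetric about $(\sigma+t)/2$, so the same bound holds throughout $[\sigma+L,t-L]$. The integral is therefore $O(\log^2v)$, and \eqref{Qt} follows.

Since $\frac d{dt}H_0=fp_1$ for a chain with force $f$, \eqref{track}, \eqref{ode} and (b) also give
\begin{equation}\label{en}
H_0(Z(s+4))=H_0(Y(s))+o(1)=H_0(\omega)+o(1).
\end{equation}

At time $t=s+4$ we have $w\ge e^{3v}$, and $\rho=\kappa/w$ is exponentially small. From $\tilde q_1=q_1-\log(1+w)$ and \eqref{ode},
\begin{equation}\label{first}
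\tilde q_1=y(t)+O(\log v),\qquad\tilde p_1=\dot y(t)+o(1).
\end{equation}
Let $\hat Z(t)$ consist of the particles $2,\dots,N$ of $\tilde X(t)$. By \eqref{same}, these are the corresponding particles of $\iota(Z',\lambda,w)$.

For $n\ge1$ we have $\Theta_0/\Theta_n\le1/w$ and $|\dot\Theta_n|/\Theta_n\le Cv$. So the coordinates of $\hat Z(t)$ are within $O(v/w)$ of their limits as $w\to\infty$ with $Z'$ fixed. The limiting state has measure $(x-\lambda)^2\nu_{Z'}$, because
\[
\Delta_{n+1}(\nu+\gamma\delta_\lambda)=\Delta_{n+1}(\nu)+\gamma\,\Delta_n((x-\lambda)^2\nu).
\]
By \eqref{lip}, then,
\[
q_1(V_{\sigma-t}\hat Z(t))=Q_t(\sigma)-\log\int(x-\lambda)^2d\pi_\sigma+o(1),
\]
where $\pi_\sigma$ is the probability measure proportional to $e^{-(\sigma-t)x}\nu_Z$. By \eqref{Q} and \eqref{Qt}, $\int e^{\pm x}d\pi_\sigma\le v^C$. Hence $\int x^2d\pi_\sigma=O(\log^2v)$, and the logarithm above is $2\log v+o(1)$. We have shown that
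\begin{equation}\label{hat}
q_1(V_{\sigma-t}\hat Z(t))-Q(\sigma)+2\log v=\begin{cases}O(\log v)&\text{for }|\sigma|=O(v),\\ o(1)&\text{for }|\sigma|\le2.\end{cases}
\end{equation}
The first momentum of $\iota(Z',\lambda,w)$ is $\lambda+O(v/w)$, and its first $b_n^2$ is $O(v^2/w)$. So \eqref{ins} and \eqref{en} give
\begin{equation}\label{hat2}
H_0(\hat Z(t))=H_0(\omega)+o(1).
\end{equation}

Estimates \eqref{hat} and \eqref{hat2} persist up to time $t_0$. Indeed, $\hat Z$ is a chain with force $e^{\tilde q_1-\tilde q_2}$. As long as this force is at most $e^{-v}$, \eqref{kick} shows that they persist, and by \eqref{first} the first particle stays within $o(v)$ of $y$. But then
\[
\tilde q_2-\tilde q_1\ge Q(t)-y(t)-o(v)\ge\tfrac P2(t-s_-)(s_+-t)-o(v)\ge(2-o(1))v ,
\]
so the bound on the force is maintained.

Thus $\tilde X(t_0)$ is a state of the form considered in Step 3, with parameters $(\hat\omega,\hat s_-,\hat s_+)$, where $\hat\omega=V_{-t_0}\hat Z(t_0)$. We compare $R$ at these parameters with $R(\omega,s_-,s_+)$.

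The function $Q-y$ has slopes $\pm(1+o(1))v$ near its two roots, and it has been changed by $o(v)$. So $\hat s_\pm=s_\pm+o(1)$. In the same way $\tau(\hat\omega)=\tau(\omega)+o(1)$. By concavity and \eqref{hat}, the Jacobian in Step 3 is still $(1+o(1))Pv/2$.

By \eqref{hat}, the Laplace transforms of the normalized spectral measures of $\hat\omega$ and $\omega$ differ by $o(1)$ on $[-2,2]$, where they are tight. Hence each moment differs by $o(1)$ in probability, and so does each entry of the Jacobi matrices. In particular $\varphi(\hat\omega)=\varphi(\omega)+o(1)$.

Finally, $\tilde X$ and $Y$ feel the same total force, so the difference between their sums of positions is linear in time, with slope $\lambda$. By \eqref{ins} and \eqref{det}, this difference is $-2N\log v+o(N)$ at time $-T$. As $vD\ll N$, the same is true at time $s$. It follows that $\bar q(\hat\omega)=\bar q(\omega)-2\log v+o(1)$. With \eqref{hat} at $\sigma=0$, we get $\ell(\hat\omega)=\ell(\omega)+o(1)$. With \eqref{hat2}, we get $G_M(\hat\omega)=(1+o(1))G_M(\omega)$.

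So the ratio $R(\hat\omega,\hat s_-,\hat s_+)/R(\omega,s_-,s_+)$ tends to $1$ in probability. By \eqref{R} and \eqref{dens}, the law of $\tilde X(t_0)$ has a part of mass $1-o(1)$ whose density is at most $1+o(1)$ times that of $X(t_0)$. The two laws therefore differ by $o(1)$ in total variation. Flowing back to time $-T$ proves the Proposition.

In $\iota(Y(-T),\lambda,w_-)$ we have $w_-\le e^{-vD/2}$. By \eqref{dress}, (a) and (d), any fixed coordinate of this state differs by $o(1)$ from that of $Y(-T)$. So for a bounded, uniformly continuous local function $g$,
\begin{equation}\label{loc}
\E\,g(X(\pm T))=\E\,g(Y_\pm(\pm T))+o(1),
\end{equation}
uniformly for $T\in[D,2D]$.

\step6

Now let $T$ be uniformly distributed on $[D,2D]$, independently of everything else. We show that the law of $X(-T)$ is asymptotically uniformly integrable with respect to $\mu_N$. Precisely, for every $\eta>0$ and all large $v$, it is the sum of a measure of mass at most $\eta$ and a measure whose density is bounded in $L^2(\mu_N)$, uniformly in $v$. By the Proposition, it suffices to prove this for the law of $\iota(z)$.

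By \eqref{RN} and \eqref{Q}, the ratio $G_M(\omega)/G_M(Y_-(-T))$ is tight. Since $\int|\ell|\,d\mu_M\le CN$, it follows that $\ell(Y_-(-T))/N$ is tight too. Discard an event of probability $\eta$, so that both are bounded by a constant $K$ and the estimates of Steps 3 and 4 hold. Let $\mathfrak m$ be the remaining law of $z$.

For fixed $T$, \eqref{dens} shows that $z$ has density at most $C_K/v$ with respect to $\mu_M\otimes d\lambda\,d\log w$. The point $z$ determines $T+s_-$, which is the time that $|\ba|$ takes to reach $1$. So a given $z$ can arise only from values of $T$ in an interval of length $2$. Hence $\mathfrak m$ has density at most $C_K/(vD)$. It is supported in the box
\[
B=\{|\lambda+v|\le C,\ -3vD\le\log w\le-1\},\qquad|B|\le CvD .
\]

By \eqref{ins}, for $z=(\omega',\lambda,\log w)$ we have
\[
\sigma_N(z):=\frac{G_N(\iota z)}{G_M(\omega')}=\frac{Z_M}{Z_N}\,\frac{e^{-\lambda^2/2}}{(1+w)^P}
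\exp\frac PN\Big(\ell(\omega')+\log w+2\log|\det(\lambda-J_{\omega'})|\Big).
\]
Here $Z_N=(2\pi)^{N/2}\prod_{j<N}\Gamma(Pj/N)$, so $Z_M/Z_N$ is bounded above and below. By \eqref{det}, for $\mathfrak m$-almost every $z$, $\sigma_N(z)$ is comparable to $v^{2P}e^{-\lambda^2/2}$, with constants depending on $K$. In particular $vD\sigma_N(z)\ge1$.

The density $\mathcal D$ of $\iota_*\mathfrak m$ with respect to $\mu_N$ is a sum over the preimages under $\iota$, and each term is at most $C_K/(vD\sigma_N)$. At the point $\iota(z)$, one preimage is $z$. Any other contributing preimage $z_k$ comes from an eigenvalue of $\omega'$. This eigenvalue also defines a preimage $z_k'$ of $\omega'$ under the insertion map from $M-1$ to $M$ particles.

The weights in $z_k$ and $z_k'$ differ by a factor of at most $2$. The determinants differ by a factor between $N^{-2}$ and $C$, by (c). Thus $z_k'\in B$, and the formula above, together with \eqref{ins}, shows that $\sigma_M(z_k')$ is comparable to $\sigma_N(z_k)$. Hence
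\[
\mathcal D(\iota z)\le C_K+\frac{C_K}{vD}\sum_{z'\in\iota^{-1}(\omega')}\frac{1_B(z')}{\sigma_M(z')}.
\]
By the change of variables formula, the sum has integral $|B|$ with respect to $\mu_M(d\omega')$. The $\omega'$-marginal of $\mathfrak m$ is at most $C_K\mu_M$. So
\[
\int\mathcal D^2\,d\mu_N=\int\mathcal D(\iota z)\,d\mathfrak m(z)\le C_K,
\]
as claimed.

\step7

Let $F\circ U_t=e^{i\alpha t}F$. Replacing $F$ by $F/(1+|F|)$, we may assume that $|F|\le1$. Choose a smooth, compactly supported local function $g$ with $|g|\le1$ and $\int|F-g|\,d\mu\le\epsilon$. By \eqref{transfer},
\begin{equation}\label{almost}
\int|g\circ U_t-e^{i\alpha t}g|\,d\mu_N\le2\epsilon+o(1)\qquad(|t|\le3D),
\end{equation}
and likewise for $\mu_M$. We write $\approx$ for equality up to an error that tends to $0$ as $v\to\infty$ and then $\epsilon\to0$.

Let $T$ be uniform on $[D,2D]$, so that $3D-T$ has the same law. By Step 6, we may apply \eqref{almost} with $t=3D$ to the state $X(-T)$. This gives
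\[
\E\,e^{i\alpha T}g(X(-T))\approx\E\,e^{-i\alpha T}g(X(T)).
\]
By \eqref{loc}, we may replace $X$ by $Y_-$ on the left and by $Y_+$ on the right. By \eqref{RN}, the law of $V_{s_-}\omega$ is uniformly integrable with respect to $\mu_M$, so \eqref{almost} applies to $Y_-$. We obtain
\[
\int\chi_-(s)h(s)\,ds\approx\E\,e^{-i\alpha T}g(Y_+(T)),\qquad
h(s):=e^{-i\alpha s}\int\varphi\;g\circ V_s\,d\mu_M .
\]
The right side does not depend on $\chi_-$. This is the key point: $Y_+$ carries no record of the time at which the flight began.

Let $\mathcal L_0$ be the generator of $V_t$, so that $\mathcal L=\mathcal L_0+P\partial_{p_1}$ generates $U_t$. Moving the derivatives in $s$ onto $\varphi G_M$, we see that $|h''|\le C$ independently of $v$ and $g$, and that
\[
h'(0)=-\int g\,(i\alpha+\mathcal L_0+Pp_1)\varphi\,d\mu+o(1).
\]
Take $\chi_-$ supported in $[0,\delta]$, and compare it with its translate by $\delta$. Letting $v\to\infty$, then $\epsilon\to0$, then $\delta\to0$, we find that
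\[
\int F\,(i\alpha+\mathcal L_0+Pp_1)\varphi\,d\mu=0 .
\]
By linearity this holds for all smooth, compactly supported local $\varphi$.

On the other hand, $F$ is an eigenfunction of $U_t$, so
\begin{equation}\label{eig}
\int F\,(i\alpha+\mathcal L)\varphi\,d\mu=0
\end{equation}
for every smooth local $\varphi$ with $\varphi,\mathcal L\varphi\in L^1(\mu)$. Subtracting, we get $\int F(\partial_{p_1}-p_1)\varphi\,d\mu=0$. This says that $F$ does not depend on $p_1$.

The rest is an induction of the kind used for chains with noise \cite{FFL}. Suppose that $F$ does not depend on $p_1,r_1,\dots,p_n$. In \eqref{eig} take $\varphi=p_n\theta$, where $\theta$ is a test function of $r_n,p_{n+1},\dots$. Integrating over the earlier variables gives
\[
\int F\,(\partial_{r_n}+b_n^2-P)\theta\,d\mu=0 .
\]
So $F$ does not depend on $r_n$. Next take $\varphi=(b_n^2-P)\theta$, where $\theta$ is a test function of $p_{n+1},r_{n+1},\dots$. Since $b_n^2$ has mean and variance $P$, we get
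\[
\int F\,(\partial_{p_{n+1}}-p_{n+1})\theta\,d\mu=0 .
\]
So $F$ does not depend on $p_{n+1}$. By Kolmogorov's zero--one law, $F$ is constant. This proves the Theorem.

For the Corollary, assume that $\int g\,d\mu=0$, and let $A(N,T)$ be the $L^2$ norm of the time average. By Step 1, $\lim_{N\to\infty}A(N,T_0)$ is the corresponding norm for the semi-infinite chain. By the Theorem and the mean ergodic theorem, this norm is small if $T_0$ is large. Cutting $[0,T]$ into intervals of length $T_0$ and using the invariance of $\mu$, we get
\[
A(N,T)\le A(N,T_0)+\frac{T_0}T\,\|g\|_{L^2(\mu)} .
\]
The Corollary follows.

\end{document}
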